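\documentclass[11pt,a4paper]{amsart}
\usepackage[a4paper,margin=30mm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{esint}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{definition}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\W}{\mathrm{W}}
\newcommand{\LL}{\mathrm{L}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\Var}{\mathrm{Var}}
\newcommand{\dx}{\,\mathrm{d}x}
\newcommand{\dy}{\,\mathrm{d}y}
\newcommand{\dt}{\,\mathrm{d}t}
\newcommand{\dH}{\,\mathrm{d}\mathcal{H}^{n-1}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
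\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title[The optimal growth range for strong local minimizers]{The optimal growth range in the sufficiency theorem for strong local minimizers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the growth conditions under which a $C^1$ extremal of a strongly $p$-quasiconvex integrand, with strictly positive second variation, has to be a strong local minimizer. For homogeneous integrands with $(p,q)$-growth, $1<p\le q$, and Dirichlet conditions in dimension $n\ge2$, this is so if and only if $q\le\max\{p+1,\frac{np}{n-1}\}$. For $\LL^p$-local and $\W^{1,p}$-local minimizers the exact condition is $q\le\frac{np}{n-1}$. The positive part is proved by cutting a variation along suitably chosen spheres. The counterexamples are smooth and have a large number of components. They are built from a quasiconvex function that vanishes near the origin and yet reproduces the divergence of a prescribed vector field. As consequences, we obtain a sufficiency theorem for polyconvex energies with no upper growth bound, and we remove the coercivity assumption from the sufficiency theorem with natural growth and mixed boundary conditions.
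\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The sufficiency problem of Weierstrass asks when a solution of the Euler-Lagrange equation minimizes a variational integral among all uniformly close competitors. For scalar functions of several variables it was solved by Hestenes \cite{Hes}. For vector-valued maps, quasiconvexity in the interior and at the free boundary are necessary conditions \cite{Mey,BM}. Ball conjectured in \cite[Section 6.2]{Ball} that strict forms of them, together with the strict positivity of the second variation, are sufficient at a smooth extremal. Lipschitz regularity of the extremal is not enough, by an example of Kristensen and Taheri \cite{KT}.

Grabovsky and Mengesha \cite{GM} proved the conjecture for $C^1$ extremals of coercive integrands with growth of order $p\ge2$. Campos Cordero \cite[Theorem 3.1]{CC} gave another proof, based on Zhang's theorem on minimality in small balls \cite{Zh1}. Her statement requires no coercivity for the Dirichlet problem with $p=2$, and she asked whether this assumption can also be dropped for $p>2$. The method was carried over to domains with conical points in \cite{CKo} and to $\mathcal A$-quasiconvex integrands in \cite{KV}. In all these results the integrand is bounded above by the same power $|z|^p$ that appears in the strong quasiconvexity condition. Such a bound does not come from any of the necessary conditions, and it excludes the usual energies of nonlinear elasticity.

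It is therefore natural to keep the strong $p$-quasiconvexity and to assume only that $|F(z)|\le c(1+|z|^q)$ for some $q\ge p$. In dimension $n$, Fonseca and Mal\'y \cite{FM} proved lower semicontinuity for such integrands when $q<\frac{np}{n-1}$, and Gmeineder and Kristensen \cite{GK} proved partial regularity of relaxed minimizers when $q<\min\{p+1,\frac{np}{n-1}\}$. For the sufficiency problem, the strongest result known to us is due to Campos Cordero and Kristensen \cite{CKr}. Their G{\aa}rding inequality and their analysis of nonlinear Rayleigh quotients give local minimality for the Dirichlet problem when
\[
p=2\qquad\text{and}\qquad q<\min\Big\{3,\frac{2n}{n-1}\Big\}.
\]

The purpose of this paper is to find the exact range. In Section \ref{SecSuff} we prove the sufficiency theorem for the Dirichlet problem whenever
\begin{equation}\label{range}
p>1\qquad\text{and}\qquad q\le\max\Big\{p+1,\frac{np}{n-1}\Big\};
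\end{equation}
see Theorem \ref{ThmSuff}. The two exponents call for different arguments. For $q\le p+1$ we extend the traces of a variation outwards from small balls and average over their positions, as is done with cubes in \cite{CKr}. The additional point is that uniform smallness of the variation replaces the Sobolev embedding on the spheres. For $q>p+1$ the error made in freezing the gradient of the extremal is no longer controlled by the $p$-energy. We then apply quasiconvexity to the whole competitor, on the cells of a Whitney decomposition of the set where the gradient of the variation is large.

Sections \ref{SecH} and \ref{SecCounter} show that the theorem fails for every $n\ge2$, every $p>1$ and every $q$ outside \eqref{range}; see Theorem \ref{ThmCounter}. Thus Ball's conjecture is false if no upper growth bound is imposed, however large the power in the coercivity. The integrand in the example is smooth and coercive, and it is convex near the range of the gradient of the extremal, which is a quadratic polynomial. The variations transport a conserved quantity along a thin tube, in the spirit of Mal\'y's example for the determinant when $p<n-1$ \cite{Mal}. Minors provide conserved quantities only of the orders $1,\dots,n$, and the main work is to construct a substitute of arbitrary order. The same construction shows that lower semicontinuity fails for every $q>\frac{np}{n-1}$, even when $p>n$.

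The last section combines these results and gives two applications. One concerns polyconvex energies that may take the value $+\infty$. The other answers the question on coercivity from \cite{CC}, also for mixed boundary conditions.

We point out the limits of the results. Only homogeneous integrands are considered, and a free boundary is allowed only for $q=p$. The number of components in the counterexamples is large and depends on $n$, $p$ and $q$. Finally, in the single case $q=\frac{np}{n-1}>p+1$ our proof of strong local minimality uses the usual pointwise lower bound on the integrand, and we do not know whether it is needed there.

\section{Preliminaries}

Throughout, $n\ge2$, $\Omega\subseteq\R^n$ is a bounded Lipschitz domain, $1<p\le q<\infty$ and
\[
q_*:=\frac{np}{n-1}.
\]
We study the functional
\[
\F(v):=\int_\Omega F(\nabla v)\dx
\]
near a map $u\in C^1(\overline\Omega,\R^N)$, which we extend to an element of $C^1_c(\R^n,\R^N)$. We write $\mathcal R:=\nabla u(\overline\Omega)$ and, for $r>1$,
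\[
E_r(z):=(1+|z|^2)^{\frac r2}-1.
\]
This function is convex. It is comparable to $|z|^2$ for $|z|\le1$ and to $|z|^r$ for $|z|\ge1$, so that $E_p$ is comparable to the function $|V|^2$ of \cite{CC}. The assumptions on $F\colon\R^{N\times n}\to\R$ are the following.
\begin{itemize}
\item[(H0)] $F$ is quasiconvex, and it is of class $C^2$ in a neighbourhood of $\mathcal R$.
\item[(H1)] $|F(z)|\le c_1(1+|z|^q)$ for every $z\in\R^{N\times n}$.
\item[(H2)] There is $c_2>0$ such that, for every $A\in\mathcal R$ and every compactly supported Lipschitz map $\varphi\colon\R^n\to\R^N$,
\[
c_2\int_{\R^n}E_p(\nabla\varphi)\dx\le\int_{\R^n}\big(F(A+\nabla\varphi)-F(A)\big)\dx.
\]
\end{itemize}
These allow $F$ to be unbounded below. The pointwise coercivity condition
\begin{equation}\tag{PC}
F(z)\ge c|z|^p-C\qquad\text{for some }c,C>0\text{ and all }z
\end{equation}
is assumed only where this is stated.

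\begin{notation}
Balls are open, and $tB$ is the concentric dilate of the ball $B$. The Lebesgue measure of a set $S$ is $|S|$, and $\fint$ denotes an average. The letters $c,C$ stand for positive constants that may change from line to line and never depend on the variation. We denote by $M$ the uncentred Hardy-Littlewood maximal operator on $\R^n$. Besides its weak $(1,1)$ and strong $(2,2)$ bounds, we use the maximal theorem in the form
\begin{equation}\label{max}
\int_{\R^n}E_p(Mf)\dx\le C\int_{\R^n}E_p(f)\dx .
\end{equation}
\end{notation}

Let $\Gamma\subseteq\partial\Omega$ be closed and nonempty, with $\mathcal H^{n-1}(\Gamma\cap B(x,r))\ge cr^{n-1}$ for $x\in\Gamma$ and $r\le1$. The space $\Var$ consists of the Lipschitz maps $\varphi\colon\overline\Omega\to\R^N$ that vanish on $\Gamma$. General sets $\Gamma$ are allowed in this section, in Proposition \ref{PropGarding} and in Corollary \ref{CorMixed}. Everywhere else $\Gamma=\partial\Omega$, and variations are extended by zero.

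\begin{definition}
We call $u$ a \textbf{stable extremal} if there is $c_3>0$ such that, for every $\varphi\in\Var$,
\[
\int_\Omega\langle F'(\nabla u),\nabla\varphi\rangle\dx=0
\qquad\text{and}\qquad
\int_\Omega F''(\nabla u)[\nabla\varphi,\nabla\varphi]\dx\ge c_3\int_\Omega|\nabla\varphi|^2\dx .
\]
\end{definition}

\begin{definition}
Let $X$ be $\LL^s$ or $\W^{1,p}$. We call $u$ an \textbf{$X$-local minimizer} if there is $\delta>0$ such that $\F(u)\le\F(u+\varphi)$ for all $\varphi$ in the $\W^{1,q}$-closure of $\Var$ with $\|\varphi\|_X<\delta$. A \textbf{strong local minimizer} is an $\LL^\infty$-local minimizer.
\end{definition}

For $A\in\mathcal R$ and $x\in\Omega$ we define the shifted integrands
\[
F_A(z):=F(A+z)-F(A)-\langle F'(A),z\rangle,\qquad G(x,z):=F_{\nabla u(x)}(z),
\]
and we set $G(x,\cdot):=0$ for $x\notin\Omega$. At a stable extremal, $\F(u+\varphi)-\F(u)=\int_\Omega G(x,\nabla\varphi)\dx$ for $\varphi\in\Var$. Moreover, by Taylor's formula there is $\lambda_0>0$ such that
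\begin{equation}\label{weak}
\int_\Omega G(x,\nabla\psi)\dx\ge\frac{c_3}4\int_\Omega|\nabla\psi|^2\dx\qquad\text{if }\psi\in\Var\text{ and }\|\nabla\psi\|_{\LL^\infty}\le\lambda_0 .
\end{equation}

\begin{lemma}\label{LemShift}
Assume \textup{(H0)} and \textup{(H1)}. There are a constant $C$ and a modulus of continuity $\omega_0$ such that, for $A,A'\in\mathcal R$ and $z\in\R^{N\times n}$:
\begin{itemize}
\item[(i)] $|F_A(z)|\le CE_q(z)$;
\item[(ii)] if $q\le p+1$, then $|F_A(z)-F_{A'}(z)|\le\omega_0(|A-A'|)E_p(z)$;
\item[(iii)] if $q\le p+1$, $|\xi|\le1$ and $0<\eps<1$, then
\[
|F_A(z+\xi)-F_A(z)-F_A(\xi)|\le(\eps+C|\xi|)E_p(z)+C\eps^{-1}|\xi|^2 .
\]
\end{itemize}
\end{lemma}

\begin{proof}
Since $F$ is separately convex, \cite[Proposition 2.32]{Dac} gives
\begin{equation}\label{lip}
|F(z)-F(z')|\le C(1+|z|+|z'|)^{q-1}|z-z'| .
\end{equation}
Fix $r_0>0$ such that $F''$ is uniformly continuous on the $r_0$-neighbourhood of $\mathcal R$. For $|z|<r_0$, (i) and (ii) follow from Taylor's formula. For $|z|\ge r_0$, (i) follows from (H1), and \eqref{lip} bounds the left hand side of (ii) by $C|A-A'|(|z|+|z|^{q-1})$. In the same way, $|F_A(z+\xi)-F_A(z)|$ is at most $C|\xi|(|z|+|\xi|)$ if $|z|\le1$, and at most $C|\xi||z|^{q-1}$ if $|z|\ge1$. Young's inequality and (i) then give (iii).
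\end{proof}

We also need the Lipschitz truncation of Acerbi and Fusco \cite{AF}, with the level chosen as in \cite{DMS}.

\begin{lemma}\label{LemTrunc}
For every $\sigma\in(0,1)$ there is $\lambda_\sigma>0$ with the following property. If $\varphi\in\Var$ and $g:=M(|\nabla\varphi|\one_\Omega)$, then there are $\lambda\in[\lambda_\sigma,\sigma]$ and $\psi\in\Var$ such that $\psi=\varphi$ on $\Omega\cap\{g\le\lambda\}$ and
\[
\lambda^2|\{g>\lambda\}|\le\sigma\int_\Omega E_p(\nabla\varphi)\dx,\qquad|\nabla\psi|\le C\lambda,\qquad\|\psi\|_{\LL^\infty}\le\|\varphi\|_{\LL^\infty}.
\]
The constant $C$ does not depend on $\sigma$.
\end{lemma}

\begin{proof}
By \eqref{max},
\[
\sum_{k\ge0}(2^{-k}\sigma)^2|\{g>2^{-k}\sigma\}|\le\frac43\int_{\R^n}\min\{g,1\}^2\dx\le C\int_\Omega E_p(\nabla\varphi)\dx .
\]
Hence one of the first $\lceil C/\sigma\rceil$ levels $\lambda=2^{-k}\sigma$ satisfies the first inequality. For $x,y\in\Omega$ we have the standard consequences of the Poincar\'e and trace inequalities
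\[
|\varphi(x)-\varphi(y)|\le C|x-y|\big(g(x)+g(y)\big),\qquad|\varphi(x)|\le C\dist(x,\Gamma)\,g(x).
\]
So $\varphi$ is $C\lambda$-Lipschitz on $\Gamma\cup(\Omega\cap\{g\le\lambda\})$. We extend it from this set and compose the extension with the projection onto the closed ball of radius $\|\varphi\|_{\LL^\infty}$.
\end{proof}

\section{A sufficiency theorem under \texorpdfstring{$(p,q)$}{(p,q)}-growth}\label{SecSuff}

This section contains the positive half of our results.

\begin{theorem}\label{ThmSuff}
Let $F$ satisfy \textup{(H0)--(H2)} and let $u\in C^1(\overline\Omega,\R^N)$ be a stable extremal. Then there are $c,\delta>0$ such that
\begin{equation}\label{goal}
\F(u+\varphi)-\F(u)\ge c\int_\Omega E_p(\nabla\varphi)\dx
\end{equation}
for $\varphi\in\W^{1,q}_0(\Omega,\R^N)$, in each of the following cases:
\begin{itemize}
\item[(a)] $q\le p+1$ and $\|\varphi\|_{\LL^\infty}<\delta$;
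\item[(b)] $q\le q_*$ and $\|\nabla\varphi\|_{\LL^p}<\delta$;
\item[(c)] $q\le q_*$ and $\|\varphi\|_{\LL^1}<\delta$, provided that \textup{(PC)} holds if $q=q_*$.
\end{itemize}
\end{theorem}

\begin{remark}
The space $\W^{1,q}_0$ cannot in general be replaced by $\W^{1,p}_0$, because of cavitation \cite{BMu}. For example, take $n=N=3$, $u(x)=x$ and $F(z)=\eps|z|^2+|\det z|$ with $\eps$ small.
\end{remark}

By (H1) and approximation, it is enough to prove \eqref{goal} for $\varphi\in\Var$. We first establish the tools for localizing such a variation.

\subsection{Cutting a variation along spheres}

Multiplying $\varphi$ by a cut-off function produces an error of order $\int|\nabla\varphi|^q$, which we cannot control. We therefore mollify $\varphi$ first, at a scale equal to the distance to the cut. This device goes back to \cite{FM}. The estimate below includes both endpoint exponents.

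\begin{lemma}\label{LemSmooth}
Let $\varphi\colon\R^n\to\R^N$ be Lipschitz with compact support, and let $\Sigma$ be the union of spheres $S_1,\dots,S_J$. Put
\[
g:=M|\nabla\varphi|,\qquad a_j:=\int_{S_j}E_p(g)\dH,\qquad d:=\dist(\cdot,\Sigma).
\]
Then there is a Lipschitz map $\varphi_\Sigma$ that agrees with $\varphi$ on $\Sigma$ and satisfies, almost everywhere,
\begin{equation}\label{point}
|\nabla\varphi_\Sigma(x)|\le C\min\Big\{\fint_{B(x,d(x))}|\nabla\varphi|\dy,\ \frac1{d(x)}\fint_{B(x,d(x))}|\varphi|\dy\Big\}.
\end{equation}
If $h>0$ does not exceed the radius of any $S_j$, then
\begin{equation}\label{layer}
\int_{\{d<h\}}E_q(\nabla\varphi_\Sigma)\dx\le C\sum_{j=1}^J(h+\kappa_j)a_j,
\end{equation}
where we may take $\kappa_j=\|\varphi\|_{\LL^\infty}$ if $q\le p+1$, and $\kappa_j=a_j^{1/(n-1)}$ if $q\le q_*$. Here $C=C(n,p,q)$.
\end{lemma}

\begin{proof}
Let $\eta_t$ be a standard mollifier supported in $B(0,t)$, and set $\varphi_\Sigma(x):=(\varphi*\eta_{d(x)})(x)$ off $\Sigma$. The derivatives of $(x,t)\mapsto(\varphi*\eta_t)(x)$ can be placed on either factor, and $d$ is $1$-Lipschitz. This gives \eqref{point}.

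Let $t=d(x)<h$ and let $y\in S_j$ be a point of $\Sigma$ nearest to $x$. On $S_j\cap B(y,t)$, which has area at least $ct^{n-1}$, we have $g\ge2^{-n}\fint_{B(x,t)}|\nabla\varphi|$. So, for a suitable $C_0=C_0(n)$, the number $D:=|\nabla\varphi_\Sigma(x)|/C_0$ satisfies
\[
D\le g(y),\qquad D\le\|\varphi\|_{\LL^\infty}/t,\qquad E_p(D)\le Ca_jt^{1-n}.
\]
Put $\gamma:=1$ in the first case of the statement and $\gamma:=\frac p{n-1}$ in the second, so that $q\le p+\gamma$. If $D\le1$, then $E_q(D)\le CE_p(g(y))$. If $D>1$, then $g(y)>1$ and $D^\gamma\le C\kappa_j/t$, whence
\[
E_q(D)\le C\min\{g(y)^\gamma,\kappa_j/t\}^{1+\frac p\gamma}.
\]
Now
\[
\int_0^\infty\min\{g(y)^\gamma,\kappa_j/t\}^{1+\frac p\gamma}\dt=\Big(1+\frac\gamma p\Big)\kappa_j\,g(y)^p .
\]
We obtain \eqref{layer} by integrating in the normal coordinates $(y,t)$ on both sides of each $S_j$, whose Jacobian is at most $2^{n-1}$.
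\end{proof}

In the next lemma the variation is left unchanged on a cell $P$ and is modified only outside of it. We write $\omega(r):=\sup\{|\nabla u(x)-\nabla u(y)|:|x-y|\le4r\}$.

\begin{lemma}\label{LemCell}
Assume \textup{(H0)--(H2)}. Let $B$ be a ball of radius $r$, let $P\subseteq B$ be open, and let $\varphi,\tilde\varphi\colon\R^n\to\R^N$ be Lipschitz maps that agree on $\partial P$. Then, for $A\in\mathcal R$,
\begin{equation}\label{cell1}
\int_PF_A(\nabla\varphi)\dx\ge c_2\int_PE_p(\nabla\varphi)\dx-C\int_{2B}E_q(\nabla\tilde\varphi)\dx .
\end{equation}
If $\varphi\in\Var$, then
\begin{equation}\label{cell2}
\int_PG(x,\nabla\varphi)\dx\ge c_0\int_PE_p(\nabla\varphi)\dx-C\int_{2B}E_q(\nabla\tilde\varphi)\dx-C\omega(r)^2|B| .
\end{equation}
The constants $c_0,C>0$ do not depend on $B$ or $P$.
\end{lemma}

\begin{proof}
Let $a$ be the mean value of $\tilde\varphi$ on $2B$. Take $\zeta\in C_c^\infty(2B)$ with $\one_B\le\zeta\le1$ and $|\nabla\zeta|\le2/r$. The map $\psi$ that equals $\varphi-a$ on $P$ and $\zeta(\tilde\varphi-a)$ elsewhere is Lipschitz with compact support. Hence $\int F_A(\nabla\psi)\ge c_2\int E_p(\nabla\psi)$ by (H2). By Lemma \ref{LemShift}(i) and the Poincar\'e inequality for the convex function $E_q$,
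\[
\int_{\R^n\setminus P}|F_A(\nabla\psi)|\dx\le C\int_{2B}\Big(E_q(\nabla\tilde\varphi)+E_q\Big(\frac{\tilde\varphi-a}r\Big)\Big)\dx\le C\int_{2B}E_q(\nabla\tilde\varphi)\dx .
\]
This proves \eqref{cell1}.

For \eqref{cell2} we may assume that there is $x_0\in B\cap\Omega$. Put $A:=\nabla u(x_0)$ and $v(x):=u(x)-Ax$, so that $|\nabla v|\le\omega(r)\le C$ on $2B$. We apply \eqref{cell1} to $v+\varphi$ and $v+\tilde\varphi$. On $P\cap\Omega$ we have the identity
\[
F_A(\nabla v+\nabla\varphi)-G(x,\nabla\varphi)=F_A(\nabla v)+\langle F'(\nabla u)-F'(A),\nabla\varphi\rangle,
\]
and almost everywhere on $P\setminus\Omega$ the left hand side equals $F_A(\nabla v)$. In both cases it is at most
\[
C\omega(r)^2+C\omega(r)|\nabla\varphi|\le\eps E_p(\nabla\varphi)+C_\eps\omega(r)^2 .
\]
Also, on $2B$ we have $E_p(\nabla v+\nabla\varphi)\ge cE_p(\nabla\varphi)-C\omega(r)^2$ and $E_q(\nabla v+\nabla\tilde\varphi)\le CE_q(\nabla\tilde\varphi)+C\omega(r)^2$. A small choice of $\eps$ gives \eqref{cell2}.
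\end{proof}

\subsection{From a G{\aa}rding inequality to local minimality}

Under natural growth, the following step is carried out in \cite{CC,CKo} by means of a decomposition theorem for sequences. We use Lemma \ref{LemTrunc} instead.

\begin{proposition}\label{PropGarding}
Assume \textup{(H0)} and \textup{(H1)} with $q\le p+1$, and let $u$ be a stable extremal. Suppose that, for some $c_4,c_5>0$ and $\delta\in(0,\infty]$,
\begin{equation}\label{garding}
\int_\Omega G(x,\nabla\varphi)\dx\ge c_4\int_\Omega E_p(\nabla\varphi)\dx-c_5\int_\Omega E_p(\varphi)\dx
\end{equation}
for all $\varphi\in\Var$ with $\|\varphi\|_{\LL^\infty}\le2\delta$. Then there are $c,\delta'>0$ such that \eqref{goal} holds for all $\varphi\in\Var$ with $\|\varphi\|_{\LL^\infty}\le\delta$ and $\|\varphi\|_{\LL^p}\le\delta'$.
\end{proposition}

\begin{proof}
Let $I:=\int_\Omega E_p(\nabla\varphi)\dx$. By \eqref{garding} we may assume that $c_4I\le2c_5\int_\Omega E_p(\varphi)\dx$, so that $I$ is as small as we wish if $\delta'$ is small. For $\sigma$ to be chosen, take $\lambda$ and $\psi$ from Lemma \ref{LemTrunc}. Put $b:=\varphi-\psi$ and $O:=\Omega\cap\{g>\lambda\}$. Then $b$ vanishes on $\Omega\setminus O$, $\|b\|_{\LL^\infty}\le2\delta$ and $|O|\le\lambda_\sigma^{-2}I$.

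If $|O|\le|\Omega|/2$, then $|b(x)|\le C\int_O|\nabla b(y)||x-y|^{1-n}\dy$ in $\Omega$. The integral of this kernel over $O$, in either variable, is at most $C|O|^{1/n}$. For small $|O|$, Jensen's inequality and Fubini's theorem therefore give
\[
\int_\Omega E_p(b)\dx\le C|O|^{\frac1n}\int_\Omega E_p(\nabla b)\dx .
\]
We apply Lemma \ref{LemShift}(iii) on $O$ with $z=\nabla b$ and $\xi=\nabla\psi$. Then we use \eqref{weak} for $\psi$ and \eqref{garding} for $b$. For small $\sigma$ this yields
\[
\int_\Omega G(x,\nabla\varphi)\dx\ge\frac{c_3}4\int_\Omega|\nabla\psi|^2\dx+\big(c_4-\eps-C\sigma-C|O|^{\frac1n}\big)\int_\Omega E_p(\nabla b)\dx-\frac{C\sigma}\eps I .
\]
Since $E_p(\nabla\varphi)\le C(|\nabla\psi|^2+E_p(\nabla b))$, the claim follows by choosing $\eps$, $\sigma$ and $\delta'$ small, in this order.
\end{proof}

\subsection{Proof of the sufficiency theorem}

\begin{proof}[Proof of Theorem \ref{ThmSuff}]
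For $\varphi\in\Var$ we write $g:=M|\nabla\varphi|$ and $I:=\int_\Omega E_p(\nabla\varphi)\dx$.

\medskip\noindent
\textit{Step 1. Proof of (a).} Fix $r\le1$ with $\omega_0(\omega(r))\le c_2/2$, and suppose that $\|\varphi\|_{\LL^\infty}\le h\le r$. For $y\in\R^n$ let $B:=B(y,r)$ and $\Sigma:=\partial B$. On $\{d\ge h\}$, \eqref{point} gives $|\nabla\varphi_\Sigma|\le Ch^{-1}M|\varphi|\le C$. We use \eqref{cell1} with $P=B$, $\tilde\varphi=\varphi_\Sigma$ and $A\in\nabla u(B\cap\Omega)$. Together with Lemma \ref{LemShift}(ii) and \eqref{layer}, it gives
\[
\int_BG(x,\nabla\varphi)\dx\ge\frac{c_2}2\int_BE_p(\nabla\varphi)\dx-Ch\int_{\partial B}E_p(g)\dH-\frac C{h^2}\int_{2B}(M|\varphi|)^2\dx .
\]
This inequality is trivial if $B\cap\Omega=\emptyset$. We integrate it over $y\in\R^n$, divide by $|B|$ and use \eqref{max}, to find
\[
\int_\Omega G(x,\nabla\varphi)\dx\ge\Big(\frac{c_2}2-\frac{Ch}r\Big)I-\frac C{h^2}\int_\Omega|\varphi|^2\dx .
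\]
For small $h$ this is \eqref{garding} with $2\delta=h$, and Proposition \ref{PropGarding} applies.

\medskip\noindent
\textit{Step 2. Proof of (b).} Let $\theta\in(0,\frac12)$ be small and put $\sigma:=\theta^{2n+1}$. Take $\lambda$ and $\psi$ from Lemma \ref{LemTrunc}, and consider the open set
\[
O:=\{g>\lambda\}\cup\{M(E_p(g))>\theta^{n-1}\}\subseteq\R^n .
\]
By the weak $(1,1)$ inequality and \eqref{max},
\begin{equation}\label{sizeO}
\lambda^2|O|\le\sigma I+C\sigma^2\theta^{1-n}I\le C\sigma I .
\end{equation}
Almost everywhere on $\Omega\setminus O$ we have $\nabla\varphi=\nabla\psi$, and $|G(x,\nabla\psi)|\le C\lambda^2$ on $O$. So \eqref{weak} implies
\begin{equation}\label{good}
\int_{\Omega\setminus O}G(x,\nabla\varphi)\dx\ge c\int_{\Omega\setminus O}E_p(\nabla\varphi)\dx-C\sigma I .
\end{equation}

Take a Whitney covering of $O$ by balls $B(x_i,\rho_i)$ with $\rho_i=\frac1{20}\dist(x_i,\R^n\setminus O)$. Thus each ball $B(x_i,4\rho_i)$ meets at most $C(n)$ of the balls $B(x_j,4\rho_j)$. When it does so we write $j\sim i$, and then $\frac12\rho_i\le\rho_j\le2\rho_i$. Since $B(x_i,21\rho_i)$ is not contained in $O$,
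\begin{equation}\label{stop}
\fint_{B(x_i,21\rho_i)}|\nabla\varphi|\dx\le\lambda,\qquad\fint_{B(x_i,21\rho_i)}E_p(g)\dx\le\theta^{n-1}.
\end{equation}
Choose $r_i\in[\rho_i,2\rho_i]$ such that $B_i:=B(x_i,r_i)$ satisfies
\[
a_i:=\int_{\partial B_i}E_p(g)\dH\le\frac1{\rho_i}\int_{B(x_i,2\rho_i)}E_p(g)\dx\le C(\theta\rho_i)^{n-1}.
\]
The open sets $P_i:=B_i\setminus\bigcup_{j<i}\overline{B_j}$ partition $O$ up to a null set, and $\partial P_i\subseteq\Sigma_i:=\bigcup_{j\sim i}\partial B_j$.

We apply Lemma \ref{LemSmooth} to $\Sigma_i$ with $h=\theta\rho_i$ and $\kappa_j=a_j^{1/(n-1)}\le C\theta\rho_j$. On $2B_i$ we have $d\le r_i$. Hence \eqref{point} and \eqref{stop} give $|\nabla\varphi_{\Sigma_i}|\le C\theta^{-n}\lambda\le C$ on $2B_i\cap\{d\ge h\}$. Therefore
\[
\int_{2B_i}E_q(\nabla\varphi_{\Sigma_i})\dx\le C\theta\sum_{j\sim i}\int_{B(x_j,2\rho_j)}E_p(g)\dx+C\theta^{-2n}\lambda^2|B_i| .
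\]
By \eqref{sizeO}, $|B_i|\le C\lambda_\sigma^{-2}I$. So, if $\delta$ is small in terms of $\theta$, then $\omega(r_i)\le\lambda_\sigma\le\lambda$ for all $i$. We now add the inequalities \eqref{cell2} for the cells $P_i$. By \eqref{max} and \eqref{sizeO},
\[
\int_OG(x,\nabla\varphi)\dx\ge c_0\int_OE_p(\nabla\varphi)\dx-C\theta I-C\theta^{-2n}\lambda^2|O|\ge c_0\int_OE_p(\nabla\varphi)\dx-C\theta I .
\]
The constants here and in \eqref{good} do not depend on $\theta$. For small $\theta$, the sum of the two inequalities is \eqref{goal}.

\medskip\noindent
\textit{Step 3. Reduction of (c) to strong convergence.} If (c) fails, there are $\varphi_k\in\Var$ with
\begin{equation}\label{contra}
\varphi_k\to0\ \text{ in }\LL^1,\qquad\int_\Omega G(x,\nabla\varphi_k)\dx<\frac{I_k}k,\qquad\text{where }I_k:=\int_\Omega E_p(\nabla\varphi_k)\dx .
\end{equation}
To contradict (b), it is enough to show that $I_k\to0$ along a subsequence. Inequality \eqref{cell2} with $P=B\supseteq\overline\Omega$ and $\tilde\varphi=0$ shows that $(I_k)$ is bounded. Hence so is $\int E_p(g_k)\dx$, where $g_k:=M|\nabla\varphi_k|$.

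We shall use the following observation. Let $\Sigma_k$ be unions of a fixed number of spheres, with radii in a fixed compact subset of $(0,\infty)$. Suppose that the integrals $a_{j,k}$ of $E_p(g_k)$ over these spheres are bounded, and put $\tilde\varphi_k:=(\varphi_k)_{\Sigma_k}$. By \eqref{point}, $|\nabla\tilde\varphi_k|\le Ch^{-n-1}\|\varphi_k\|_{\LL^1}$ at distance at least $h$ from $\Sigma_k$. Thus $\nabla\tilde\varphi_k\to0$ in measure. Letting $k\to\infty$ and then $h\to0$ in \eqref{layer}, we also get, for each fixed ball $B'$,
\begin{equation}\label{limit}
\limsup_{k\to\infty}\int_{B'}E_{q_*}(\nabla\tilde\varphi_k)\dx\le C\limsup_{k\to\infty}\sum_ja_{j,k}^{\frac n{n-1}} .
\end{equation}
For $q<q_*$, Vitali's convergence theorem then gives $\int_{B'}E_q(\nabla\tilde\varphi_k)\dx\to0$.

\medskip\noindent
\textit{Step 4. The case $q<q_*$.} Given $\rho\in(0,1)$, cover $\overline\Omega$ by at most $C\rho^{-n}$ balls $B(x_i,\rho)$. For each $k$ enlarge their radii to values in $[\rho,2\rho]$ for which $a_{i,k}\le C/\rho$. Form disjoint cells as in Step 2, and let $\Sigma_k$ be the union of all the spheres. By \eqref{cell2} and Step 3,
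\[
\liminf_{k\to\infty}\Big(\int_\Omega G(x,\nabla\varphi_k)\dx-c_0I_k\Big)\ge-C\omega(2\rho)^2 .
\]
Since $\rho$ is arbitrary, \eqref{contra} implies that $I_k\to0$.

\medskip\noindent
\textit{Step 5. The case $q=q_*$.} Now the cost \eqref{limit} of a single sphere need not be small. We use the blow-up method \cite{FMu} and cut along many small spheres. By (PC) there is $c'\in(0,c_0]$ such that
\[
f_k:=G(\cdot,\nabla\varphi_k)-c'E_p(\nabla\varphi_k)\ge-C .
\]
These functions vanish outside $\Omega$, and by \eqref{contra} they are bounded in $\LL^1$. For a subsequence, $f_k\mathcal L^n$ and $E_p(g_k)\mathcal L^n$ converge weakly$^*$ to measures $\nu$ and $\mu$. The singular part of $\nu$ is nonnegative, and $\nu(\R^n)\le-c'\limsup I_k$. It is therefore enough to prove that the density of $\nu$ with respect to $\mathcal L^n$ is nonnegative almost everywhere.

At almost every $x_0$ this density exists and there is $m\ge0$ such that $|\mu-m\mathcal L^n|(B(x_0,r))=o(r^n)$. Fix such a point, on which the constants may now depend, and let $s\in(0,\frac14)$. Cover $\partial B(x_0,r)$ by at most $Cs^{1-n}$ balls $B(y_j,sr)$ centred on it. Choose $r_{j,k}\in[sr,2sr]$ such that the integral $a_{j,k}$ over $\partial B(y_j,r_{j,k})$ is at most $(sr)^{-1}\int_{B(y_j,2sr)}E_p(g_k)\dx$. If $r$ is small in terms of $s$, then
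\[
\limsup_{k\to\infty}a_{j,k}\le\frac{\mu\big(\overline{B(y_j,2sr)}\big)}{sr}\le C(sr)^{n-1}.
\]
So the right hand side of \eqref{limit} is at most $Cs^{1-n}(sr)^n=Csr^n$.

The boundary of the cell $P_k:=B(x_0,r)\cup\bigcup_jB(y_j,r_{j,k})$ lies in the union of the small spheres. Moreover $P_k\subseteq B:=B(x_0,(1+2s)r)$ and $|B\setminus P_k|\le Csr^n$. We use \eqref{cell2} on $P_k$ and $f_k\ge-C$ on $B\setminus P_k$. Since the measures $(f_k+C)\mathcal L^n$ are nonnegative, we obtain
\[
\nu(\overline B)\ge\limsup_{k\to\infty}\int_Bf_k\dx\ge-C\big(s+\omega(2r)^2\big)r^n .
\]
We divide by $|B|$, let $r\to0$ and then let $s\to0$. The density of $\nu$ at $x_0$ is nonnegative, and the proof is complete.
\end{proof}

\section{A quasiconvex function that reproduces the divergence}\label{SecH}

The counterexamples need a quasiconvex function that acts as a null Lagrangian on certain gradients but vanishes near the origin. It can then be rescaled with any power without affecting the integrand on bounded sets. In this section all constants depend only on $n$.

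\begin{theorem}\label{ThmH}
Let $m:=n^2+2n$. There are $R\ge1$, $\rho>0$ and a Lipschitz quasiconvex function $H\colon\R^{m\times n}\to\R$, vanishing on $B(0,\rho)$, with the following property. For every ball $B\subseteq\R^n$ and every $b\in C_c^\infty(B,\R^n)$ with $|\nabla b|\le1$, there is $w\in C_c^\infty(RB,\R^m)$ such that
\[
|\nabla w|\le R\qquad\text{and}\qquad H(\nabla w)\le\Div b\quad\text{in }\R^n .
\]
\end{theorem}

We write maps into $\R^m=\R^{n\times n}\times\R^n\times\R^n$ as $w=(w^1,w^2,w^3)$, and matrices as $z=(z^1,z^2,z^3)$. The field $b$ will be the third component. The first two form a fixed pattern that surrounds its support. Take $\zeta_0\in C_c^\infty(B(0,3))$ equal to $1$ near $\overline{B(0,2)}$, and a smooth nondecreasing $\vartheta$ with $\vartheta=0$ on $[0,1]$ and $\vartheta=1$ on $[2,\infty)$. Define
\[
v^1(y):=\zeta_0(y)\,y\otimes y,\qquad v^2(y):=(\vartheta(|y|)-1)\,y .
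\]
For $|y|\le2$ we have $\nabla v^1(y)=Ly$, where $L$ is the linear map given by $(Ly)^{ij}_k=\delta_{ik}y_j+\delta_{jk}y_i$. The matrix $\mathrm I_n+\nabla v^2(y)$ is symmetric and positive semidefinite. It vanishes for $|y|\le1$ and equals $\mathrm I_n$ for $|y|\ge2$.

Fix $\rho\in(0,\frac12)$ such that $\det(\mathrm I_n+\xi)\ge\frac12$ for $|\xi|\le\rho$. For $\eps\in(0,\frac15)$ consider the compact set $K:=K_0\cup\overline{B(0,\rho)}$, where
\[
K_0:=\big\{(\nabla v^1(y),\nabla v^2(y),\xi):\ |y|\le3,\ |\xi|\le1,\ \text{and }\xi=0\text{ if }|y|>\eps\big\}.
\]
Let $\ell(z):=\tr z^3$ on $K_0$ and $\ell:=0$ on $\overline{B(0,\rho)}$. If $z\in K_0$ and $z^3\ne0$, then $z^2=-\mathrm I_n$. So $\ell$ is well defined and Lipschitz on $K$, and we extend it to a bounded Lipschitz function on $\R^{m\times n}$. Theorem \ref{ThmH} will follow from the next estimate.

\begin{proposition}\label{PropRigid}
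If $\eps=\eps(n)$ is small enough, then every compactly supported Lipschitz map $w\colon\R^n\to\R^m$ satisfies
\[
\Big|\int_{\R^n}\ell(\nabla w)\dx\Big|\le C\int_{\R^n}\dist(\nabla w,K)\dx .
\]
\end{proposition}

The idea is that $\ell(\nabla w)$ is essentially supported in small balls, each surrounded by an annulus on which $w^3$ is constant. The first component encodes the position $y$ in the pattern and forces it to be a dilation of $x$. The second prevents other matrices of $K$ from appearing in the annulus. The linear dependence on the error is in the spirit of the transition layer estimates of Ball and James \cite{BJ}. Positions are also recovered from gradients, for a periodic pattern and a different purpose, in \cite{CKK}.

Let $\mathcal T$ be the space of maps $T(x)=a+\tau x$ with $a\in\R^n$ and $\tau\in\R$.

\begin{lemma}\label{LemKorn}
Let $B$ be a ball, $W\in\W^{1,2}(B,\R^{n\times n})$ and $\pi\in\LL^2(B,\R^n)$. Then there is $T\in\mathcal T$ such that $\|\pi-T\|_{\LL^2(B)}\le C\|\nabla W-L\pi\|_{\LL^2(B)}$.
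\end{lemma}

\begin{proof}
By scaling, let $B$ be the unit ball, and put $\xi:=\nabla W-L\pi$. For $i\ne j$, the symmetry of the second derivatives of $W^{ii}$ and $W^{ij}$ gives
\begin{equation}\label{curl}
2\partial_j\pi_i=\partial_i\xi^{ii}_j-\partial_j\xi^{ii}_i,\qquad\partial_j\pi_j-\partial_i\pi_i=\partial_i\xi^{ij}_j-\partial_j\xi^{ij}_i .
\end{equation}
Since $\partial_i^2\pi_i=\partial_i(\partial_i\pi_i-\partial_j\pi_j)+\partial_j\partial_i\pi_j$, it follows that $\|\nabla^2\pi\|_{H^{-2}}\le C\|\xi\|_{\LL^2}$. Ne\v cas' inequality \cite{Nec} states that $\|f\|_{H^{-k}}\le C(\|\nabla f\|_{H^{-k-1}}+\|f\|_{H^{-k-1}})$ on $B$. We use it for $k=0,1$, together with the compactness of $\LL^2\subseteq H^{-1}$, to get an affine map $T_0$ with $\|\pi-T_0\|_{\LL^2}\le C\|\xi\|_{\LL^2}$. By \eqref{curl}, the constant matrix $\nabla T_0$ lies within $C\|\xi\|_{\LL^2}$ of a multiple of $\mathrm I_n$.
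\end{proof}

\begin{proof}[Proof of Proposition \ref{PropRigid}]
\textit{Step 1. Truncation and pointwise inequalities.} We have $K\subseteq B(0,R_0)$ with $R_0$ independent of $\eps$. As in \cite{Zh2}, consider the bounded set $O:=\{M(|\nabla w|\one_{\{|\nabla w|>2R_0\}})>R_0\}$. It satisfies $|O|\le C\int\dist(\nabla w,K)\dx$. Off $O$ we have $M|\nabla w|\le3R_0$, so $w$ is $CR_0$-Lipschitz there. Replacing $w$ in $O$ by a Lipschitz extension changes $\int\ell(\nabla w)$ by at most $C|O|$ and increases $\int\dist(\nabla w,K)$ by at most $C|O|$. We may therefore assume that $|\nabla w|\le\Lambda$, with $\Lambda=\Lambda(n)$ independent of $\eps$.

Let $d:=\dist(\nabla w,K)\le\Lambda$, and select measurably a point of $K$ nearest to $\nabla w(x)$. If it lies in $\overline{B(0,\rho)}$, put $\pi(x):=3\mathrm e_1$. Otherwise let $\pi(x)$ be a measurably chosen parameter $y$ for this point of $K_0$. Then $|\pi|\le3$, with equality outside a bounded set. Put
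\[
X:=\{|\pi|>2\},\qquad\Phi(x):=x+w^2(x),\qquad f:=\one_{\{|\pi|\le\eps\}}\Div w^3 .
\]
Almost everywhere, and for all unit vectors $e$, the properties of the pattern give
\begin{gather}
|\nabla w^1-L\pi|^2\le C(d+\one_X),\qquad|\nabla\Phi|\le C\big(d+\one_{\{|\pi|>1\}}\big),\label{P1}\\
\det\nabla\Phi\ge\tfrac12\one_X-Cd,\qquad\langle e,\nabla\Phi\,e\rangle\ge\tfrac12\one_X-d,\label{P2}\\
|\nabla w^3|\le d\quad\text{on }\{\eps<|\pi|\le2\}.\label{P3}
\end{gather}
The constants in \eqref{P1} and \eqref{P2} do not depend on $\eps$. Moreover $|\ell(\nabla w)-f|\le Cd$, so we have to prove that
\begin{equation}\label{claim}
\Big|\int_{\R^n}f\dx\Big|\le C\int_{\R^n}d\dx .
\end{equation}
Steps 2 and 3 use only \eqref{P1}, \eqref{P2} and the bounds on $\nabla w$, $d$ and $\pi$. These are invariant under $w\mapsto w(x+s\,\cdot)/s$, and the constants obtained from them are independent of $\eps$.

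\medskip\noindent
\textit{Step 2. Choice of a good radius.} We claim that there is $\kappa>0$ with the following property. If $\fint_{B(x,2s)}(|\pi|^2+d)\le\kappa$, then there are $t\in[s,2s]$ and $T\in\mathcal T$ such that
\begin{equation}\label{goodradius}
\int_{B(x,t)}|\pi-T|^2\dy\le C\int_{B(x,t)}d\dy .
\end{equation}
Assume $x=0$ and $s=1$, and write $B_t:=B(0,t)$. For $t\in[1,2]$ let
\[
D(t):=\int_{B_t}d\dy,\qquad U(t):=D(t)+|B_t\cap\{|\pi|>1\}|\le C\kappa .
\]
By Lemma \ref{LemKorn} and \eqref{P1} there are $T_t\in\mathcal T$ with
\begin{equation}\label{korn}
\int_{B_t}|\pi-T_t|^2\dy\le C\big(|X\cap B_t|+D(t)\big)\le CU(t).
\end{equation}
In particular $\int_{B_1}|T_t|^2\le C\kappa$, so $|T_t|\le\frac12$ on $B_2$ if $\kappa$ is small. Then $|\pi-T_t|\ge\frac12$ wherever $|\pi|>1$, and \eqref{korn} gives $U(t)\le C(|X\cap B_t|+D(t))$.

For almost every $t$, the isoperimetric inequality for Jacobians (see \cite{Mu}) reads
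\[
\Big|\int_{B_t}\det\nabla\Phi\dy\Big|\le C\Big(\int_{\partial B_t}|\nabla\Phi|^{n-1}\dH\Big)^{\frac n{n-1}} .
\]
By \eqref{P1} and the bound on $\nabla\Phi$, the last integral is at most $CU'(t)$. Estimating $|X\cap B_t|$ by \eqref{P2}, we arrive at
\[
U(t)\le C_1U'(t)^{\frac n{n-1}}+C_1D(t)\qquad\text{for almost every }t\in[1,2].
\]
Suppose that $U>2C_1D$ on all of $[1,2]$. Then the Lipschitz function $U$ is positive and $(U^{1/n})'\ge c$, which contradicts $U(2)\le C\kappa$ for small $\kappa$. Hence $U(t)\le2C_1D(t)$ for some $t$, and \eqref{korn} gives \eqref{goodradius}.

\medskip\noindent
\textit{Step 3. Propagation of smallness.} We claim that there is $\kappa_1\in(0,1)$ such that
\begin{equation}\label{propag}
Md(x)\le\kappa_1\ \text{ and }\fint_{B(x,s)}|\pi|^2\le\kappa_1\quad\Longrightarrow\quad\fint_{B(x,t)}(|\pi|^2+d)\le\kappa\ \text{ for }t=2s,\,8s .
\end{equation}
By scaling, it is enough to consider a sequence $(w_j,\pi_j,d_j)$ with $d_j\to0$ in $\LL^1_{\mathrm{loc}}(\R^n)$ and $\pi_j\to0$ in $\LL^2(B_1)$, and to show that $\pi_j\to0$ in $\LL^2_{\mathrm{loc}}(\R^n)$ along a subsequence. We may assume that $\Phi_j-\Phi_j(0)\to\Phi_\infty$ locally uniformly and that $\one_{X_j}$ converges weakly$^*$ to some $\theta\ge0$. By \eqref{P2}, $\langle e,\nabla\Phi_\infty e\rangle\ge\theta/2$ for all unit vectors $e$. In particular $\Phi_\infty$ is a monotone map.

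Suppose that there is a largest finite $r\ge1$ such that $\pi_j\to0$ in $\LL^2(B_r)$. By \eqref{P1}, $\Phi_\infty=0$ on $\overline{B_r}$. Let $x\in\partial B_r$, $0<h<1$ and $|y-x|\le h$. Monotonicity gives $\langle\Phi_\infty(y),y-y'\rangle\ge0$ for all $|y'|\le r$. Hence $\langle\Phi_\infty(y),y\rangle\ge r|\Phi_\infty(y)|$, and so
\[
\langle\Phi_\infty(y),x\rangle\ge(r-h)|\Phi_\infty(y)| .
\]
For a unit vector $e$ orthogonal to $x$, this implies $|\langle e,\Phi_\infty(y)\rangle|\le\sqrt{2h}\,|\Phi_\infty(y)|\le Ch^{3/2}$. By the divergence theorem,
\[
\fint_{B(x,h)}\theta\dy\le2\fint_{B(x,h)}\langle e,\nabla\Phi_\infty e\rangle\dy\le C\sqrt h .
\]
Lemma \ref{LemKorn} and \eqref{P1} now give $T_j\in\mathcal T$ with $\limsup_j\fint_{B(x,h)}|\pi_j-T_j|^2\le C\sqrt h$. The set $B(x,h)\cap B_r$, on which $\pi_j\to0$, contains a ball of radius $h/2$. As $T_j$ is affine, it follows that $\limsup_j\fint_{B(x,h)}|T_j|^2\le C\sqrt h$, and then the same bound holds for $\pi_j$.

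Thus, for small $h$ and large $j$, Step 2 applies on $B(x,h)$. It provides $T_j'\in\mathcal T$ with $\pi_j-T_j'\to0$ in $\LL^2(B(x,h/2))$. Since $\pi_j\to0$ on an open subset of this ball, $T_j'\to0$. So $\pi_j\to0$ in $\LL^2$ near every point of $\partial B_r$, which contradicts the choice of $r$.

\medskip\noindent
\textit{Step 4. The local structure.} We now fix $\eps$ with $(84\eps)^2<\kappa_1/4$. For a small $\eta\in(0,\kappa_1)$, let $Z$ be the set of Lebesgue points $x$ of $\pi$ at which $|\pi(x)|\le\eps$ and $Md(x)\le\eta$. We claim that each $x\in Z$ is the centre of a ball $B_x$ for which there is $T_x\in\mathcal T$ with
\begin{equation}\label{bubble}
\int_{B_x}|\pi-T_x|^2\dy\le C\int_{B_x}d\dy\qquad\text{and}\qquad|T_x|>20\eps\ \text{ on }\partial B_x .
\end{equation}

The average of $|\pi|^2$ on $B(x,s)$ tends to $|\pi(x)|^2<\kappa_1$ as $s\to0$, and to $9$ as $s\to\infty$. So it equals $\kappa_1$ for some $s$, which is bounded independently of $x$. By \eqref{propag} and Step 2, there are pairs $(t_1,T_1)$ and $(t_2,T_2)$ satisfying \eqref{goodradius}, with $t_1\in[s,2s]$ and $t_2\in[4s,8s]$. In particular $\fint_{B(x,s)}|\pi-T_i|^2\le C\eta$. We fix $\eta$ so small that this implies
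\[
|T_1-T_2|\le\eps\ \text{ on }\overline{B(x,8s)}\qquad\text{and}\qquad\fint_{B(x,s)}|T_1|^2\dy\ge\frac{\kappa_1}4 .
\]
If neither pair satisfied \eqref{bubble}, we would have $|T_1|\le21\eps$ at a point of each of the two spheres. These points are at least $2s$ apart, so the dilation factor $\tau$ of $T_1$ would satisfy $|\tau|\le21\eps/s$. Then $|T_1|\le84\eps$ on $B(x,s)$, contrary to the choice of $\eps$. This proves the claim.

Put $D_x:=B_x\cap\{|T_x|<4\eps\}$. If $D_x\ne\emptyset$, then $\{|T_x|\le20\eps\}$ is a closed ball that meets $B_x$ but not $\partial B_x$. In that case $D_x$ is a ball and $5D_x\subseteq B_x$. We show that
\begin{equation}\label{local}
\Big|\int_{D_x}f\dy\Big|+\int_{B_x\setminus D_x}|f|\dy\le C\int_{B_x}d\dy .
\end{equation}
By \eqref{bubble}, the set $Y:=B_x\cap\{|\pi-T_x|\ge\eps\}$ has measure at most $C\int_{B_x}d$. The bounded function $f$ vanishes on $B_x\setminus(D_x\cup Y)$, which gives the estimate for the second term. For the first term, let $\zeta\in C_c^\infty(D_x)$ be a standard cut-off function equal to $1$ on $\frac12D_x$, and let $A_x:=D_x\setminus\frac12D_x$. We have $|\pi|<5\eps$ on $D_x\setminus Y$ and $|\pi|>\eps$ on $A_x\setminus Y$. So \eqref{P3} yields
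\[
\int_{D_x}|f-\zeta\Div w^3|\dy+\int_{A_x}|\nabla w^3|\dy\le C\int_{B_x}d\dy .
\]
The annulus $A_x$ is connected because $n\ge2$. If $a$ is the mean value of $w^3$ on it, the Poincar\'e inequality gives
\[
\Big|\int_{D_x}\zeta\Div w^3\dy\Big|=\Big|\int_{A_x}\langle w^3-a,\nabla\zeta\rangle\dy\Big|\le C\int_{A_x}|\nabla w^3|\dy,
\]
and \eqref{local} follows.

\medskip\noindent
\textit{Step 5. The covering argument.} By Besicovitch's theorem, $Z$ is covered by countably many of the balls $B_x$ with bounded overlap. We call them $B_i$, and we write $D_i$ for the corresponding sets. By Vitali's covering lemma there is a disjoint family $(D_i)_{i\in\mathcal I}$ such that every nonempty $D_j$ lies in $5D_i$, and hence in $B_i$, for some $i\in\mathcal I$. Consequently
\[
Z\setminus\bigcup_{i\in\mathcal I}D_i\subseteq\bigcup_j(B_j\setminus D_j).
\]
Indeed, a point of the left hand side lies in some $B_j$, and if it lies in $D_j$, then it lies in $B_i\setminus D_i$ for some $i\in\mathcal I$. Outside $Z$, the function $f$ vanishes almost everywhere on $\{Md\le\eta\}$. By \eqref{local} and the weak $(1,1)$ inequality,
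\[
\Big|\int_{\R^n}f\dx\Big|\le\sum_{i\in\mathcal I}\Big|\int_{D_i}f\dx\Big|+\sum_j\int_{B_j\setminus D_j}|f|\dx+C|\{Md>\eta\}|\le C\int_{\R^n}d\dx .
\]
This is \eqref{claim}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ThmH}]
With $\eps$ and $C$ from Proposition \ref{PropRigid}, put $H_0:=\ell+C\dist(\cdot,K)$. This function is continuous, bounded below and of linear growth. Let $H$ be its quasiconvex envelope. By \cite[Theorem 6.9]{Dac}, $H(z)$ is the infimum of $\fint_{B(0,1)}H_0(z+\nabla w)\dx$ over $w\in\W^{1,\infty}_0(B(0,1),\R^m)$. So Proposition \ref{PropRigid} gives $H(0)\ge0$, while $H\le H_0=0$ on $B(0,\rho)$. Being separately convex, $H$ is subharmonic, and by the maximum principle it vanishes on $B(0,\rho)$. It is Lipschitz by \eqref{lip} with $q=1$.

After a translation and a dilation we may assume that $B=B(0,\eps)$. Then $w:=(v^1,v^2,b)$ is supported in $B(0,3)$ and $\nabla w\in K_0$ everywhere. Hence $H(\nabla w)\le\ell(\nabla w)=\Div b$, and we can take $R:=\max\{3/\eps,R_0\}$.
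\end{proof}

\section{Stable extremals that are not local minimizers}\label{SecCounter}

We now show that none of the exponents in Theorem \ref{ThmSuff} can be increased beyond \eqref{range}, and that $q_*$ is the limit for parts (b) and (c).

\begin{theorem}\label{ThmCounter}
Let $n\ge2$, $p>1$ and $q>q_*$, and let $\Omega\subseteq\R^n$ be a bounded Lipschitz domain. Then there are $N=N(n,p,q)$, an integrand $F\in C^\infty(\R^{N\times n})$ and a quadratic polynomial $u\colon\R^n\to\R^N$ with the following properties.
\begin{itemize}
\item[(i)] $c|z|^p\le F(z)\le C(1+|z|^q)$, and the inequality in \textup{(H2)} holds at every $A\in\R^{N\times n}$. Its constant is uniform on bounded sets, and it is independent of $A$ if $p\ge2$.
\item[(ii)] $u$ is a stable extremal. In fact, $F''(\nabla u(x))$ is positive definite for every $x$.
\item[(iii)] For all small $s>0$ there is $\varphi_s\in C_c^\infty(\Omega,\R^N)$ with $\F(u+\varphi_s)<\F(u)$, and $\varphi_s\to0$ in $\W^{1,p}$ as $s\to0$. If $q>p+1$, then also $\varphi_s\to0$ uniformly.
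\end{itemize}
\end{theorem}

The integrand is convex except for a term $W$, which is a sum of rescaled copies of $H$ and vanishes near the extremal. Along a chain of balls we make the contributions of $W$ telescope. What is left is a negative bump at one end, where it lowers the energy, and a positive bump at the other end, where it has no effect.

\begin{proof}
After a translation and a dilation we may assume that $B(0,4)\subseteq\Omega$. Fix $\tilde q\in(q_*,q)$, with $\tilde q>p+1$ if $q>p+1$, and put
\[
\gamma:=\frac q{\tilde q}>1,\qquad\beta:=n-1-\frac{np}{\tilde q}>0,\qquad L_k:=2^{\gamma^k}\quad(k\ge0).
\]
Let $H$, $m$, $R$ and $\rho$ be given by Theorem \ref{ThmH}, and fix an integer $P_1>20R$. The construction involves a small $\sigma\in(0,1)$, a large integer $P_2$ depending on $\sigma$, and the parameter $s$. The constants $C$ in Steps 1, 3 and 4 do not depend on any of these three.

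\medskip\noindent
\textit{Step 1. Superposition of scales.} Let $H_k$ be a mollification of $z\mapsto L_k^qH(z/L_k)$. We take it so fine that it differs from this function by at most $\sigma/2$ and vanishes on $B(0,\rho L_k/2)$. Then $H_k$ is smooth and quasiconvex, and $|H_k(z)|\le CL_k^{q-1}|z|$. For $i\in\mathbb Z/P_2\mathbb Z$ let
\[
W_i:=\sum_{k\equiv i\ (\mathrm{mod}\ P_2)}H_k .
\]
The sum is locally finite, so $W_i$ is smooth and quasiconvex and vanishes near $0$. Since $L_{k+1}\ge2^{\gamma-1}L_k$, we have $\sum_{l\le k}L_l^{q-1}\le CL_k^{q-1}$. It follows that $|W_i(z)|\le C|z|^q$.

We choose $P_2$ so large that
\begin{equation}\label{level}
W_i(L_kz)\le L_k^qH(z)+\sigma L_k^p\qquad\text{if }|z|\le R\text{ and }k\equiv i\ (\mathrm{mod}\ P_2).
\end{equation}
To see that this is possible, note that the terms of index greater than $k$ vanish for large $P_2$. Terms of smaller index occur only if $k\ge P_2$, and their sum is at most
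\[
CL_{k-P_2}^{q-1}L_k=CL_k^{1+(q-1)\gamma^{-P_2}} .
\]
As $p>1$ and $L_k\ge L_{P_2}$, this is at most $\frac\sigma2L_k^p$ when $P_2$ is large.

\medskip\noindent
\textit{Step 2. The integrand and the extremal.} Let $N:=1+mP_1P_2$. We split $z\in\R^{N\times n}$ into its first row and blocks $z^{a,i}\in\R^{m\times n}$, indexed by $a\in\mathbb Z/P_1\mathbb Z$ and $i\in\mathbb Z/P_2\mathbb Z$. Let $\Theta$ be a smooth convex function with $\Theta(t)=0$ for $t\le-1$ and $\Theta(t)=t$ for $t\ge1$. It is nonnegative, nondecreasing and $1$-Lipschitz. Define
\[
F(z):=\sigma\sum_{\alpha=1}^N\sum_{l=1}^n(1+z_{\alpha l}^2)^{\frac p2}+\Theta\big(z_{11}+W(z)\big),\qquad W(z):=\sum_{a,i}W_i(z^{a,i}),
\]
and $u(x):=(x_1x_2,0,\dots,0)$.

The second term of $F$ is quasiconvex by Jensen's inequality. The second derivative of $(1+t^2)^{p/2}$ is at least $c(1+t^2)^{(p-2)/2}$, so the first term provides the inequality in (H2) with the stated uniformity. This gives (i). Near the range of $\nabla u$ we have $W=0$, so $F''$ is positive definite there. The only nonzero entries of $F'(\nabla u)$ are the entry $(1,1)$, which depends only on $x_2$, and the entry $(1,2)$, which depends only on $x_1$. Hence $\Div F'(\nabla u)=0$, and (ii) holds.

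\medskip\noindent
\textit{Step 3. A chain of balls.} For $0<s<1/(5R)$ and $|t|\le3$ put
\[
r(t):=\max\Big\{\delta,\ s-\frac{3-|t|}{20R}\Big\},\qquad\delta:=s^{1+\frac1\beta}.
\]
Then $r\le s$, $r(\pm3)=s$, $|r'|\le\frac1{20R}$ and
\begin{equation}\label{rbeta}
\int_{-3}^3r(t)^\beta\dt\le Cs^{\beta+1}.
\end{equation}
Choose $3=t_0>t_1>\dots>t_J=-3$ such that $1\le\int_{t_{j+1}}^{t_j}r^{-1}\dt\le2$, and put $r_j:=r(t_j)$. On $[t_{j+1},t_j]$ we have $|\log(r/r_j)|\le\frac1{10}$, and so $\frac12r_j\le t_j-t_{j+1}\le3r_j$. For $0\le j<J$ let
\[
B_j:=B(t_j\mathrm e_2,5Rr_j)\subseteq B(0,4).
\]
If $B_j$ meets $B_l$ and $r_j\ge r_l$, then $|t_j-t_l|\le10Rr_j$. Hence $r\ge r_j/2$ between these two points, and $|j-l|\le20R$. So balls whose indices are distinct and congruent modulo $P_1$ are disjoint.

Fix a nonzero $\chi\in C_c^\infty(B(0,1))$ with $0\le\chi\le1$, and define
\[
\chi_t(x):=\Big(\frac s{r(t)}\Big)^n\chi\Big(\frac{x-t\mathrm e_2}{r(t)}\Big),\qquad
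b_j(x):=\int_{t_{j+1}}^{t_j}\chi_t(x)\Big(\mathrm e_2+\frac{r'(t)}{r(t)}(x-t\mathrm e_2)\Big)\dt .
\]
The divergence of the last integrand is $-\partial_t\chi_t$. Thus $b_j\in C_c^\infty(B(t_j\mathrm e_2,5r_j),\R^n)$ satisfies
\[
\Div b_j=\chi_{t_{j+1}}-\chi_{t_j},\qquad|\nabla b_j|\le C_1(s/r_j)^n .
\]

Let $k(j)$ be the least $k\ge0$ with $L_k^q\ge C_1(s/r_j)^n$. Since $L_k^{\tilde q}=L_{k-1}^q$ for $k\ge1$, we have
\begin{equation}\label{Lk}
L_{k(j)}\le C(s/r_j)^{n/\tilde q}.
\end{equation}
Together with \eqref{rbeta}, this gives
\begin{equation}\label{cost}
\sum_j|B_j|L_{k(j)}^p\le Cs^{np/\tilde q}\sum_jr_j^{\beta+1}\le Cs^{np/\tilde q}\int_{-3}^3r^\beta\dt\le Cs^n .
\end{equation}
We apply Theorem \ref{ThmH} to $L_{k(j)}^{-q}b_j$ and multiply the resulting map by $L_{k(j)}$. By \eqref{level}, we obtain $w_j\in C_c^\infty(B_j,\R^m)$ with
\begin{equation}\label{wj}
|\nabla w_j|\le RL_{k(j)},\qquad W_{k(j)}(\nabla w_j)\le\Div b_j+\sigma L_{k(j)}^p\one_{B_j},
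\end{equation}
where the index of $W$ is read modulo $P_2$.

\medskip\noindent
\textit{Step 4. The variation.} Let $\varphi_s$ have first component zero, and let its block $(a,i)$ be the sum of the $w_j$ with $j\equiv a$ modulo $P_1$ and $k(j)\equiv i$ modulo $P_2$. The maps in one block have disjoint supports. So \eqref{wj} gives
\[
W(\nabla u+\nabla\varphi_s)=\sum_jW_{k(j)}(\nabla w_j)\le\chi_{-3}-\chi_3+\sigma\sum_jL_{k(j)}^p\one_{B_j}.
\]
The functions $\chi_3$ and $\chi_{-3}$ take values in $[0,1]$. They are supported in $\{x_2\ge2\}$ and $\{x_2\le-2\}$, respectively. Hence
\[
\Theta(x_2+\chi_{-3}-\chi_3)=\Theta(x_2)-\chi_3 .
\]
The first term of $F$ increases by at most $C\sigma\sum_jL_{k(j)}^p\one_{B_j}$. Since $\Theta$ is nondecreasing and $1$-Lipschitz, \eqref{cost} yields
\begin{equation}\label{gain}
\F(u+\varphi_s)-\F(u)\le\Big(C\sigma-\int_{\R^n}\chi\dx\Big)s^n .
\end{equation}
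We fix $\sigma$ so small that the bracket is negative. This determines $P_2$, $N$ and $F$, independently of $s$.

No point lies in more than $P_1$ of the balls $B_j$. So $\int|\nabla\varphi_s|^p\dx\le Cs^n$ by \eqref{cost}. Finally, \eqref{Lk} and $\delta\le r_j\le s$ give
\[
\|\varphi_s\|_{\LL^\infty}\le C\max_jr_j(s/r_j)^{n/\tilde q}\le C\max\Big\{s,\ s^{\frac n\beta\left(1-\frac{p+1}{\tilde q}\right)}\Big\},
\]
which tends to zero if $\tilde q>p+1$. This proves (iii).
\end{proof}

Fonseca and Mal\'y \cite{FM} proved that, for nonnegative quasiconvex $F$ satisfying (H1) with $q<q_*$, the functional $\F$ is lower semicontinuous along sequences in $\W^{1,q}$ that converge weakly in $\W^{1,p}$. Using many chains at once, we see that $q_*$ cannot be replaced by a larger number, for any $n\ge2$ and $p>1$.

\begin{corollary}
In Theorem \ref{ThmCounter}, $F$ can be chosen so that there are also $\psi_s\in C_c^\infty(\Omega,\R^N)$ with $\psi_s\rightharpoonup0$ in $\W^{1,p}$ and $\limsup_{s\to0}\F(u+\psi_s)<\F(u)$.
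\end{corollary}

\begin{proof}
Take $\delta:=\min\{s^{1+1/\beta},s^3\}$, which preserves \eqref{rbeta}. Use two copies of each block, and place $w_j$ in the first copy if $r_j>\delta$ and in the second if $r_j=\delta$. For some $\Lambda=\Lambda(n)\ge1$, the first part of $\varphi_s$ is then supported in the two balls $B(\pm3\mathrm e_2,\Lambda s/4)$. The second part is supported within distance $\Lambda\delta/4$ of the $x_2$-axis. Let $\psi_s$ be the sum of the translates of $\varphi_s$ by the vectors
\[
\Lambda s\iota+\Lambda\delta\iota_2\,\mathrm e_1,\qquad\iota\in\mathbb Z^n,\quad|\iota|\le\frac1{4\Lambda s}.
\]
For small $s$, the translates of each part have disjoint supports in $B(0,4)$. The translates of $\chi_{\pm3}$ have disjoint supports in $\{\pm x_2\ge2\}$. The number of translates is comparable to $s^{-n}$, so the computation leading to \eqref{gain} gives $\F(u+\psi_s)\le\F(u)-c$. By \eqref{cost}, $\|\nabla\psi_s\|_{\LL^p}\le C$ and $\|\psi_s\|_{\LL^p}\le Cs$.
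\end{proof}

\section{The optimal range and further consequences}

Theorems \ref{ThmSuff} and \ref{ThmCounter} together give the characterization announced in the introduction.

\begin{theorem}
Let $n\ge2$ and $1<p\le q<\infty$. Consider all dimensions $N$, all integrands $F$ and all stable extremals $u\in C^1(\overline\Omega,\R^N)$ for which \textup{(H0)--(H2)} and \textup{(PC)} hold.
\begin{itemize}
\item[(i)] Every such $u$ is a strong local minimizer if and only if $q\le\max\{p+1,\frac{np}{n-1}\}$.
\item[(ii)] Every such $u$ is an $\LL^p$-local minimizer if and only if $q\le\frac{np}{n-1}$. The same is true with $\LL^1$ or $\W^{1,p}$ in place of $\LL^p$.
\end{itemize}
\end{theorem}

Since the endpoint $q=p+1$ is included, no upper bound at all is needed for polyconvex integrands with $p\ge n-1$. Let $\mathbf m(z)$ denote the list of all minors of $z$.

\begin{corollary}
Let $p>1$ and $p\ge\min\{n,N\}-1$. Let $F=c_2E_p+\Psi\circ\mathbf m$, where $c_2>0$ and $\Psi$ is convex and lower semicontinuous with values in $\R\cup\{+\infty\}$. Suppose that $\Psi$ is finite near $\mathbf m(\mathcal R)$, that $F$ is of class $C^2$ near $\mathcal R$ and that $u$ is a stable extremal. Put $q:=\max\{p,\min\{n,N\}\}$. Then \eqref{goal} holds for all $\varphi\in\W^{1,q}_0(\Omega,\R^N)$ with $\|\varphi\|_{\LL^\infty}$ small enough.
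\end{corollary}

\begin{proof}
Let $\tilde\Psi$ be the supremum of the affine functions that support $\Psi$ at the points of a small compact neighbourhood of $\mathbf m(\mathcal R)$. It is convex and Lipschitz, it lies below $\Psi$, and it agrees with $\Psi$ on that neighbourhood. The integrand $\tilde F:=c_2E_p+\tilde\Psi\circ\mathbf m$ satisfies (H0)--(H2) with $q\le p+1$. Since $\tilde F\le F$, with equality near $\mathcal R$, the claim follows from Theorem \ref{ThmSuff}(a) applied to $\tilde F$.
\end{proof}

In particular, this covers three-dimensional stored energies of the form $c_2|z|^2+\Psi(z,\operatorname{cof}z,\det z)$ that blow up as $\det z\to0^+$ and are infinite for $\det z\le0$.

We finish with natural growth and mixed boundary conditions. The next statement is \cite[Theorem 3.1]{CC} without its coercivity hypothesis (H3).

\begin{corollary}\label{CorMixed}
Let $\Omega$ be of class $C^1$, and let $\Gamma$ be the closure of a nonempty relatively open subset of $\partial\Omega$ with Lipschitz boundary. Let $F\in C^2(\R^{N\times n})$ satisfy \textup{(H1)} with $q=p\ge2$, and \textup{(H2)} for all $A\in\R^{N\times n}$. For every $x_0\in\partial\Omega\setminus\Gamma$ with outer normal $\mathrm n$, assume that
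\[
c_2\int_{B^-}E_p(\nabla\varphi)\dx\le\int_{B^-}\big(F(\nabla u(x_0)+\nabla\varphi)-F(\nabla u(x_0))\big)\dx
\]
for all $\varphi\in C_c^\infty(B(0,1),\R^N)$, where $B^-:=\{x\in B(0,1):\langle x,\mathrm n\rangle<0\}$. If $u$ is a stable extremal, then \eqref{goal} holds for all $\varphi\in\Var$ with $\|\varphi\|_{\LL^p}$ small enough. In particular, $u$ is an $\LL^p$-local minimizer.
\end{corollary}

\begin{proof}
Under these assumptions, the version of Zhang's theorem in \cite[Theorem 3.7]{CC} gives $r,c>0$ such that $\int_\Omega G(x,\nabla\varphi)\dx\ge c\int_\Omega E_p(\nabla\varphi)\dx$ for every $\varphi\in\Var$ supported in a ball of radius $2r$. Let $\varphi\in\Var$ be arbitrary, and let $0<h<r$ and $y\in\R^n$. We apply this inequality to $\zeta\varphi$, where $\one_{B(y,r)}\le\zeta\le\one_{B(y,r+h)}$ and $|\nabla\zeta|\le2/h$. On the annulus we use $|G(x,\nabla(\zeta\varphi))|\le CE_p(\nabla\varphi)+CE_p(\varphi/h)$. Integrating over $y$ and dividing by $|B(0,r)|$, we get
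\[
\int_\Omega G(x,\nabla\varphi)\dx\ge\Big(c-\frac{Ch}r\Big)\int_\Omega E_p(\nabla\varphi)\dx-C_h\int_\Omega E_p(\varphi)\dx .
\]
For small $h$, Proposition \ref{PropGarding} applies with $\delta=\infty$.
\end{proof}

\begin{remark}
The assumption $u\in C^1(\overline\Omega,\R^N)$ can be weakened as in \cite[Theorem 6.1]{CC}. Suppose that $F\in C^2(\R^{N\times n})$ has polynomial growth and satisfies the strict Legendre-Hadamard condition, and that $\Omega$ and the Dirichlet datum are of class $C^{1,\alpha}$. Irving \cite[Corollary 1.4]{Irv} showed that every Lipschitz extremal with gradient in $\mathrm{VMO}$ then belongs to $C^1(\overline\Omega,\R^N)$. So Theorem \ref{ThmSuff} also applies to such extremals.
\end{remark}

\end{document}
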